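# THE DISTRIBUTIVITY NUMBER AND THE LAVER PROPERTY WITH LARGE CONTINUUM

Claude

*Autonomous unpublished manuscript*

**Abstract.** We introduce a countable support iteration of ultrafilter forcings which, over a model of CH, is proper and $\aleph_2$-cc at every length. We use it to force $\mathfrak h=\mathfrak g=\kappa$ and $\mathfrak b=\mathfrak s=2^{\aleph_0}=\lambda$, for arbitrarily large regular $\kappa\le\lambda$, while keeping the Laver property. For $\kappa=\lambda$, the classical cardinal characteristics behave as in the Mathias model, with $\aleph_2$ replaced by $\lambda$.

## 1. Introduction

Laver's proof of the consistency of the Borel conjecture [Lav76] established the standard way to enlarge the continuum without adding Cohen reals: iterate with countable support. This method has settled most questions that compare two cardinal characteristics (see [BJ95] and [Bla10]). It cannot, however, make the continuum larger than $\aleph_2$, and finding substitutes for it is a long-standing problem; see [She00, §2] and [Bre17].

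The Mathias model [Bau83] shows the power of the method particularly well. It has the Laver property, so $\operatorname{cov}(\mathcal M)=\operatorname{cov}(\mathcal N)=\aleph_1$. Nevertheless the distributivity number $\mathfrak h$ of $\mathcal P(\omega)/\mathrm{fin}$ [BPS80], a lower bound for most other characteristics, equals $\aleph_2$.

The main techniques for large continuum do not reproduce this behaviour. Finite support iterations, which underlie Cichoń's maximum [GKS19] and the separation of $\mathfrak h$ from $\mathfrak b$ and $\mathfrak s$ in [DS22], add Cohen reals at limits. The shattered iterations of [Bre23] force $\operatorname{non}(\mathcal N)=\operatorname{cov}(\mathcal M)$, and hence $\mathfrak h\le\operatorname{cov}(\mathcal M)$. Adding random reals to the Laver model preserves the Borel conjecture [JSW90], but makes $\mathfrak s=\aleph_1$. The creature constructions of Fischer, Goldstern, Kellner and Shelah [FGKS17] and of Goldstern and Klausner [GK18] do combine countable supports with a large continuum. But they are $\omega^\omega$-bounding, so $\mathfrak h=\mathfrak d=\aleph_1$, a limitation discussed in [GK18, §13]. We know of no earlier model in which $\mathfrak h$ exceeds both $\operatorname{cov}(\mathcal M)$ and $\aleph_2$.

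In this paper we construct such models. As in [GK18], the chain condition holds because the rigid part of a condition is a countable ground model object. Unlike there, the remaining part consists of arbitrary names for sets in ultrafilters. Our main result is this:

**Theorem 1.1.** *Assume GCH and global square (for instance, $V=L$). Let $\aleph_2\le\kappa\le\lambda$ be regular cardinals, with $\lambda$ not the successor of a cardinal of countable cofinality. Then there is a cofinality preserving forcing poset with the Laver property which forces:*

- *(M1) $\operatorname{cov}(\mathcal M)=\operatorname{cov}(\mathcal N)=\aleph_1$,*
- *(M2) $\mathfrak b=\mathfrak s=2^{\aleph_0}=\lambda$,*
- *(M3) $\mathfrak h=\mathfrak g=\kappa$, and*
- *(M4) the Borel conjecture.*

By the usual inequalities, $\mathfrak p$, $\mathfrak e$ and both additivities are then $\aleph_1$. The other entries of Cichoń's diagram not listed above, as well as $\mathfrak a$, $\mathfrak r$, $\mathfrak u$ and $\mathfrak i$, equal $\lambda$.

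Several ingredients are borrowed. The order on our conditions and the proof of pure decision follow the iterations of Prikry-type forcings due to Magidor [Mag76] and Gitik [Git10]. Each $\omega$-block of the iteration is essentially Laver forcing with selective ultrafilters, whose Laver property is well known (see [HÖ26] for a recent study). Lemma 7.4 is a relative of Brendle's theorem that a Laver real makes $\mathfrak d=\aleph_1$ [Bre95]. The use of idempotents in Lemma 7.3 is inspired by the Galvin–Glazer proof of Hindman's theorem. The upper bound for $\mathfrak g$ uses an argument of Blass [Bla89], and the last step towards (M4) is Laver's.

The paper is organised as follows.

- Section 2 explains the plan, and Section 3 defines the iteration.
- Sections 4–6 establish local reading of names, pure decision and the Laver property.
- Sections 7 and 8 construct the ultrafilters.
- Section 9 proves (M1), (M2) and $\mathfrak h\ge\kappa$. Section 10 completes (M3), and Section 11 proves (M4).
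- Section 12 discusses limitations and open questions.

## 2. Motivation and Conventions

Each step of the iteration chooses one natural number $y_\eta$, typical for an ultrafilter $U_\eta$. So $\omega$ consecutive steps can diagonalise an ultrafilter. If all the ultrafilters are selective, we will obtain the Laver property.

The main difficulty is to find selective ultrafilters in intermediate models where $\operatorname{cov}(\mathcal M)=\aleph_1$ and the continuum is already large. At stages of uncountable cofinality, a tower of earlier generic reals generates one. At stages of countable cofinality, we show that the ground model Borel images of a single real form a reaping and dominating family. This family has size $\aleph_1$, so an $\omega_1$-tower of its members can generate the ultrafilter.

That argument needs the ultrafilters at even coordinates, the *clock*, to have a special form. The odd coordinates remain free, and we use them to lead towers through prescribed dense open sets.

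A *slalom of width $w$* is a sequence $S$ of sets with $|S(m)|\le w(m)$. We write $f\in S$ if $f(m)\in S(m)$ for all $m$. A *width* is a function $w\colon\omega\to\omega\setminus\{0\}$ tending to infinity. The *Laver property* says that every $f\in\omega^\omega$ bounded by a ground model function lies in a ground model slalom of any given ground model width.

The cardinal $\mathfrak h$ is the least number of dense open subsets of $([\omega]^\omega,\subseteq^*)$ with empty intersection. An open family is *groupwise dense* if, for every partition of $\omega$ into intervals, it contains a union of some of them. The cardinal $\mathfrak g$ is the least number of groupwise dense families with empty intersection, and $\mathfrak h\le\mathfrak g$.

An ultrafilter $U$ is selective iff it is a P-point and a Q-point, iff every 2-colouring of pairs has a homogeneous set in $U$. In that case, for any $B_1,B_2,\dots\in U$ there is $\{n_1<n_2<\dots\}\in U$ with $n_k\in B_k$ for all $k$. All of this can be found in [Bla10].

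Stronger conditions are smaller. Borel functions are coded in the ground model, and names for reals are nice names. "Almost all" means all but finitely many. We assume CH throughout.

## 3. Defining the Iteration

A *block ordinal* is an ordinal $\xi=\omega\cdot i$, and its *block* is $[\xi,\xi+\omega)$.

**Definition 3.1.** An *iteration* of length $\delta$ is a sequence $\langle\dot U_\eta\mid\eta<\delta\rangle$, where $\dot U_\eta$ is a $\mathbb P_\eta$-name for a nonprincipal ultrafilter on $\omega$. The posets are defined recursively. A condition $p\in\mathbb P_\delta$ is a function with countable domain contained in $\delta$ such that:

1. each $\eta\in\operatorname{dom}p$ is either *decided*, meaning $p(\eta)\in\omega$, or *open*, meaning that $p(\eta)$ is a nice $\mathbb P_\eta$-name for a member of $\dot U_\eta$;
2. each block contains only finitely many decided coordinates.

We let $q\le p$ if $\operatorname{dom}q\supseteq\operatorname{dom}p$ and:

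3. $q(\eta)=p(\eta)$ whenever $\eta$ is decided in $p$;
4. if $\eta$ is open in $p$, then $q{\restriction}\eta$ forces $q(\eta)\subseteq p(\eta)$ or $q(\eta)\in p(\eta)$, according as $\eta$ is open or decided in $q$;
5. only finitely many coordinates are open in $p$ and decided in $q$.

Clause 5 puts no restriction on new coordinates. Each $\mathbb P_\eta$ is a complete suborder of $\mathbb P_\delta$, with restriction as the projection. Densely many conditions decide any given $\eta$, and we write $y_\eta$ for the generic value. Note that $V[G_{\eta+1}]=V[G_\eta]$.

The *stem* $\operatorname{st}(p)\in V$ is obtained from $p$ by replacing each name by the symbol $*$. We regard stems as conditions by reading $*$ as $\omega$. We say that $y_\eta$ *obeys* $p(\eta)$ if $y_\eta=p(\eta)$ in the decided case, and $y_\eta\in p(\eta)$ in the open case.

**Fact 3.2.**

(a) If $\operatorname{st}(p)$ and $\operatorname{st}(q)$ agree on their common domain, then $p$ and $q$ have a common extension $p\wedge q$ with stem $\operatorname{st}(p)\cup\operatorname{st}(q)$.

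(b) Suppose almost all $\eta\in Z$ are open in $p$, and $\dot A_\eta$ is a $\mathbb P_\eta$-name for a member of $\dot U_\eta$. Then $p$ forces $y_\eta\in\dot A_\eta$ for almost all $\eta\in Z$. If $Z$ lies in one block, every condition forces this.

(c) Let $t$ be a stem with $\operatorname{dom}p\subseteq\operatorname{dom}t$. If $\operatorname{st}(p)$ and $t$ differ at infinitely many points of $\operatorname{dom}p$, then they are incompatible. Otherwise, in the Boolean completion,
$$p\wedge t=t\wedge\bigwedge_{\eta\in\operatorname{dom}p}\|y_\eta\text{ obeys }p(\eta)\|.$$

*Proof.* For (a), intersect the names. For (b), any extension of $p$ leaves almost all of $Z$ open, and we can shrink it there. The first part of (c) follows from clause 5.

For the second part, let $r\le t$ force that $y$ obeys $p$. Extend $r$ so that it decides the finitely many coordinates which are decided in $p$ but open in $r$. Then intersect its names with those of $p$. The result extends both $r$ and $p$. ∎

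Let $\mathbb S$ be the set of stems whose domain is a union of blocks intersected with $\delta$, ordered by reverse inclusion. A *model* is a countable $M\prec H(\chi)$ containing the iteration, for a large $\chi$. A stem $t$ with domain $M\cap\delta$ is *$M$-generic* if it contains an element of $D\cap M$ for every dense $D\subseteq\mathbb S$ in $M$. For $p\in M$ there is such a $t\supseteq\operatorname{st}(p)$.

**Lemma 3.3.** *$\mathbb P_\delta$ is $\aleph_2$-cc. Every $M$-generic stem is an $(M,\mathbb P_\delta)$-generic condition, so $\mathbb P_\delta$ is proper.*

*Proof.* The chain condition follows from CH, the $\Delta$-system lemma and Fact 3.2(a).

Let $t$ be $M$-generic, let $D\in M$ be dense open in $\mathbb P_\delta$, and let $r\le t$ belong to $D$. The stem $\operatorname{st}(r){\restriction}M$ differs from $t$ in finitely many blocks. It is therefore the image of $t$ under an automorphism of $\mathbb S$ lying in $M$, and so it is $M$-generic.

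Call $u\in\mathbb S$ *successful* if it contains the stem of a member of $D$. By genericity, $\operatorname{st}(r)$ contains some $u\in\mathbb S\cap M$ which is successful or has no successful extension. The condition $r$ itself rules out the second alternative. So there is $r'\in D\cap M$ with $\operatorname{st}(r')\subseteq u\subseteq\operatorname{st}(r)$, and $r'$ is compatible with $r$.

Finally, if $p\in M$ and $t\supseteq\operatorname{st}(p)$, then $p\wedge t$ is a generic condition below $p$. ∎

The *support* $\operatorname{supp}(\dot X)$ of a nice name is defined recursively. It is the union of $\operatorname{dom}p$ and of the sets $\operatorname{supp}(p(\eta))$ for open $\eta$, taken over all $p$ occurring in $\dot X$. It has size at most $\aleph_1$.

## 4. Reading Names Locally

**Definition 4.1.** A *window* is a pair $(t,I)$, where $t$ is a stem and $I$ is a set of open coordinates of $t$. It is *full* if $I$ contains all of them.

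Given a window, we compute Boolean values below $t$, so that $t$ becomes $1$. For $\xi\le\delta$, let $\mathbb A_\xi$ be the complete subalgebra generated by the values $\|y_\eta=n\|$ for $\eta\in I\cap\xi$ and $n<\omega$.

A name for a real is *local below $\xi$* if all its Boolean values lie in $\mathbb A_\xi$. We may then regard it as a $\mathbb P_\xi$-name. *Local* means local below $\delta$.

The window is *closed* if $\|\dot X\in\dot U_\eta\|\in\mathbb A_\eta$ for every $\eta\in I$ and every $\dot X$ that is local below $\eta$.

Borel functions of local names are local. Given Boolean values $b_n$, we write $\{n\mid b_n\}$ for the name of the set $\{n\mid b_n\in G\}$.

**Lemma 4.2.** *Let $t$ be $M$-generic, $\xi\in M$, and let $\dot X\in M$ be a nice $\mathbb P_\xi$-name. If $I$ contains all open coordinates of $t$ in $\operatorname{supp}(\dot X)$, then $\dot X$ is local below $\xi$.*

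*Proof.* We use induction on $\xi$. By Lemma 3.3, $\|n\in\dot X\|$ is a join of elements $p\wedge t$, where $p\in M$ occurs in $\dot X$. Each name $p(\eta)$ is local below $\eta$ by the induction hypothesis. So $p\wedge t\in\mathbb A_\xi$ by Fact 3.2(c). ∎

In particular, if $\operatorname{cf}\delta>\omega$, every real of $V[G_\delta]$ appears at an earlier stage.

Let $Q_\xi$ consist of the conditions $q\le t{\restriction}\xi$ with domain $\operatorname{dom}t\cap\xi$ which equal $t$ outside $I$ and whose names $q(\eta)$ are local below $\eta$. By Fact 3.2(c), we can view $Q_\xi$ as a subset of $\mathbb A_\xi$. Let $\pi_\xi(b)$ be the least element of $\mathbb A_\xi$ above $b$.

**Lemma 4.3.** *If $(t,I)$ is closed, then $Q_\xi$ is dense in $\mathbb A_\xi$. Moreover, for every $r\le t{\restriction}\xi$ in $\mathbb P_\xi$ there is $r^\flat\in Q_\xi$ with the same stem as $r$ on $I$ such that $r^\flat\le\pi_\xi(r)$.*

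*Proof.* Let $r^\flat$ agree with $t$ outside $I$, and with $r$ at the coordinates of $I$ decided by $r$. At the other $\eta\in I\cap\xi$, put
$$\|n\in r^\flat(\eta)\|=\pi_\eta\big(r{\restriction}\eta\wedge\|n\in r(\eta)\|\big)\vee\neg\pi_\eta(r{\restriction}\eta).$$
The value $\|r^\flat(\eta)\notin\dot U_\eta\|$ belongs to $\mathbb A_\eta$ by closedness, and it lies below $\pi_\eta(r{\restriction}\eta)$. It is disjoint from $r{\restriction}\eta$, since $r{\restriction}\eta$ forces $r(\eta)\subseteq r^\flat(\eta)$. Hence it is $0$, and $r^\flat\in Q_\xi$. Also $(r{\restriction}\eta)^\flat=r^\flat{\restriction}\eta$.

We argue by induction on $\xi$, so we know that $r^\flat{\restriction}\eta\le\pi_\eta(r{\restriction}\eta)$ for $\eta<\xi$. We check two claims.

*If $r\le p\in Q_\xi$, then $r^\flat\le p$.* Let $\eta\in I$ be open in $p$. If it is also open in $r$, then $r{\restriction}\eta\wedge\|n\in r(\eta)\|\le\|n\in p(\eta)\|\in\mathbb A_\eta$. Applying $\pi_\eta$, we see that $r^\flat{\restriction}\eta$ forces $r^\flat(\eta)\subseteq p(\eta)$. If $r(\eta)=n$, then $r^\flat{\restriction}\eta\le\pi_\eta(r{\restriction}\eta)\le\|n\in p(\eta)\|$.

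*Every $q\le r^\flat$ in $Q_\xi$ is compatible with $r$.* If the stems of $q$ and $r$ agree on $I$, intersect the names on $I$ and follow $r$ elsewhere. Otherwise, let $\eta$ be the last coordinate of $I$ where they differ, and let $q(\eta)=n$. Then
$$q{\restriction}\eta\le\pi_\eta\big(r{\restriction}\eta\wedge\|n\in r(\eta)\|\big).$$
So some $r'$ below $q{\restriction}\eta$ and $r{\restriction}\eta$ forces $n\in r(\eta)$. Extend $r'$ by the value $n$ at $\eta$, and combine $q$ and $r$ above $\eta$ as in the first case.

By these claims, $Q_\xi$ is a complete suborder of $\mathbb P_\xi$ below $t{\restriction}\xi$, and $r^\flat$ is a reduction of $r$. As $Q_\xi\subseteq\mathbb A_\xi$ contains the generators of $\mathbb A_\xi$, the lemma follows. ∎

Only countably many stems occur in $Q_\xi$. So for a closed window, $\mathbb A_\xi$ is ccc. Being countably generated, it has size at most $\aleph_1$.

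## 5. Pure Decision

Fix a closed window $(t,I)$, and write $\mathbb A=\mathbb A_\delta$ and $Q=Q_\delta$.

A *tail from $\xi$* is a sequence $A=\langle\dot A_\eta\mid\eta\in I\setminus\xi\rangle$, where $\dot A_\eta$ is local below $\eta$ and forced to be in $\dot U_\eta$. Put $[A]=\bigwedge_\eta\|y_\eta\in\dot A_\eta\|$. Tails can be intersected coordinatewise. By Lemma 4.3 and Fact 3.2(c):

- (T1) If $0\ne c\in\mathbb A_\xi$ and $A$ is a tail from $\xi$, then $c\wedge[A]\ne0$.
- (T2) If $q\in Q$ and $\beta$ lies above all coordinates of $I$ decided by $q$, then $q=q{\restriction}\beta\wedge[A]$ for a tail $A$ from $\beta$.

If $\eta\notin I$, then $\mathbb A_{\eta+1}=\mathbb A_\eta$. If $\eta\in I$, each $c\in\mathbb A_{\eta+1}$ has a unique representation $c=\bigvee_n(c[n]\wedge\|y_\eta=n\|)$ with $c[n]\in\mathbb A_\eta$. Define
$$L_\eta c=\big\|\{n\mid c[n]\}\in\dot U_\eta\big\|.$$
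This is a Boolean homomorphism into $\mathbb A_\eta$. Let $\dot A_\eta$ be whichever of $\{n\mid c[n]\}$ and its complement lies in $\dot U_\eta$. Then $\dot A_\eta$ is local below $\eta$, and
$$\|y_\eta\in\dot A_\eta\|\le(c\leftrightarrow L_\eta c).\tag{1}$$

**Lemma 5.1.** *For $b\in\mathbb A$ and $\xi\le\delta$, there is a unique $E_\xi b\in\mathbb A_\xi$ such that $[A]\le(b\leftrightarrow E_\xi b)$ for some tail $A$ from $\xi$.*

*Proof.* Uniqueness follows from (T1). Let $b^+_\xi$ be the join of all $c\in\mathbb A_\xi$ such that $c\wedge[A]\le b$ for some tail $A$ from $\xi$. By mixing tails over an antichain, $b_\xi^+$ is itself such a $c$. Define $b^-_\xi$ in the same way from $\neg b$. It suffices to show that $d_\xi=\neg(b^+_\xi\vee b^-_\xi)$ is $0$.

For $\eta\in I$, (1) gives $L_\eta b^\pm_{\eta+1}\le b^\pm_\eta$, and so $d_\eta\le L_\eta d_{\eta+1}$. Using (1) again, choose a tail $A$ from $\xi$ such that $d_\eta\wedge\|y_\eta\in\dot A_\eta\|\le d_{\eta+1}$ for all $\eta\in I\setminus\xi$. We show by induction on $\gamma\ge\xi$ that
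$$d_\xi\wedge[A{\restriction}\gamma]\le d_\gamma.$$
Successor steps are clear. If the inequality fails at a limit $\gamma$, then some $q\in Q_\gamma$ lies below the left side and, say, below $b^+_\gamma$. By (T2), $q{\restriction}\beta\le b^+_\beta$ for all large $\beta<\gamma$. But $q\le d_\beta$ by the induction hypothesis, a contradiction.

Since $d_\delta=0$, we obtain $d_\xi\wedge[A]=0$. So $d_\xi=0$ by (T1). ∎

For $\eta\in I$, put $b^{\eta,n}=(E_{\eta+1}b)[n]\in\mathbb A_\eta$.

**Lemma 5.2.**

(a) *$E_\xi$ is a Boolean homomorphism which fixes $\mathbb A_\xi$ pointwise. Hence it commutes with mixing over partitions of unity in $\mathbb A_\xi$. Also $E_\xi E_\gamma=E_\xi$ for $\xi\le\gamma$.*

(b) *If $\eta\in I$, then $E_\eta b=\|\{n\mid b^{\eta,n}\}\in\dot U_\eta\|$. Otherwise $E_\eta b=E_{\eta+1}b$.*

(c) *For limit $\gamma$, it is forced that $E_\beta b\leftrightarrow E_\gamma b$ holds for all large $\beta<\gamma$.*

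(d) *Let $\langle\eta_k\rangle$ be increasing with $I\subseteq\bigcup_k\eta_k$, and let $e_k\in\mathbb A$. For every $j$ there is a tail $A$ from $\eta_j$ with*
$$[A]\le\bigwedge_{k\ge j}(e_k\leftrightarrow E_{\eta_k}e_k).$$
*Consequently, it is forced that $e_k\leftrightarrow E_{\eta_k}e_k$ holds for almost all $k$.*

*Proof.* Parts (a) and (b) follow from uniqueness and (1). For (c), suppose $q\in Q_\gamma$ lies below $E_\gamma b$. By (T2), $q\le E_\beta b$ for all large $\beta<\gamma$. The same holds for $\neg b$.

For (d), intersect the witnessing tails for all $k\ge j$. This is possible because each coordinate of $I$ occurs in only finitely many of them. By (T2), any $q\in Q$ is compatible with the resulting $[A]$ once $j$ is large. ∎

The restriction of a closed window to $\mathbb P_\gamma$ is closed, and by uniqueness it has the same maps $E_\xi$ on $\mathbb A_\gamma$.

Let $\sigma$ be a finite partial function from $I$ to $\omega$. Deciding these coordinates of $t$ according to $\sigma$ produces another closed window, whose algebras are the restrictions of the old ones to $\|\sigma\subseteq y\|$. Its map $E_0$ gives a homomorphism $\mu_\sigma\colon\mathbb A\to\{0,1\}$. Explicitly, $\mu_\sigma(b)=1$ iff some $q\in Q$ whose decided part on $I$ is exactly $\sigma$ lies below $b$. Concatenating conditions and tails gives
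$$\mu_\sigma(b^{\eta,n})=\mu_{\sigma\cup\{(\eta,n)\}}(b)\qquad\text{if }\operatorname{dom}\sigma\subseteq\eta,\tag{2}$$
and
$$\mu_\sigma(b)=\mu_\sigma(b')\qquad\text{if }\operatorname{dom}\sigma\subseteq\xi\text{ and }[A]\le(b\leftrightarrow b')\text{ for a tail }A\text{ from }\xi.\tag{3}$$

## 6. The Laver Property

Call an iteration *tame* if every parameter belongs to a model $M$ such that the full window of each $M$-generic stem is closed. Initial segments of tame iterations are tame.

**Theorem 6.1.** *Consider a tame iteration of selective ultrafilters of length $\delta$. Let $\zeta\le\delta$, and let $w\in V$ be a width. Every $f\in\omega^\omega\cap V[G_\delta]$ which is bounded by some $h\in V[G_\zeta]$ lies in a slalom of width $w$ from $V[G_\zeta]$.*

*Proof.* We use induction on $\delta\ge\zeta$, for all $w$ simultaneously. Fix names $\dot f\le\dot h$ and a condition $p$. Take $M$ as in the definition of tameness, containing these objects and $\zeta$. Take an $M$-generic $t\supseteq\operatorname{st}(p)$, with full window $(t,I)$. By Lemma 4.2, $\dot f$ is local and $\dot h$ is local below $\zeta$.

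For $\zeta\le\xi\le\delta$ and $\eta\in I\setminus\zeta$, define functions $f_\xi\in V[G_\xi]$ and $f^n_\eta\in V[G_\eta]$ by
$$\|f_\xi(m)=l\|=E_\xi\|\dot f(m)=l\|,\qquad\|f^n_\eta(m)=l\|=\|\dot f(m)=l\|^{\eta,n}.$$
They are well defined and bounded by $h$, because $\dot f(m)$ has finitely many possible values once $\dot h(m)$ is known. We have $f_\delta=f$ and $f_{\eta+1}=f_\eta^{y_\eta}$. By Lemma 5.2, $f_\eta$ is the pointwise $U_\eta$-limit of the $f^n_\eta$, and $f_\gamma=\lim_{\beta\to\gamma}f_\beta$ pointwise at limits $\gamma$.

Let $v=\lfloor w^{1/3}\rfloor$, and choose $m_k$ such that $v(m)>k$ for all $m\ge m_k$. In $V[G_\eta]$, selectivity gives $B_\eta=\{n_1<n_2<\dots\}\in U_\eta$ such that $f^{n_k}_\eta$ agrees with $f_\eta$ below $m_k$. The sets $\{f^n_\eta(m)\mid n\in B_\eta\}$ therefore have size at most $v(m)$. Their sequence is coded by a function bounded in $V[G_\zeta]$. So the induction hypothesis gives a slalom $T_\eta\in V[G_\zeta]$ of width $v^2$ with $f^n_\eta\in T_\eta$ for all $n\in B_\eta$.

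Take a model $M'$ containing $t$, $v$, $\zeta$ and names for all the $T_\eta$, and an $M'$-generic stem $t'\supseteq t$. Enumerate the $\mathbb P_\zeta$-names in $M'$ for slaloms of width $v^2$ as $\langle\dot T^k\mid k<\omega\rangle$. By Lemma 3.3, $t'$ forces each $T_\eta$ to be some $T^k$. In $V[G_\zeta]$, put
$$S(m)=\{f_\zeta(m)\}\cup\bigcup\{T^k(m)\mid k+1<v(m)\}.$$
Then $S$ has width $w$, and $t'$ forces for each $\eta$ that $T_\eta(m)\subseteq S(m)$ for almost all $m$.

It follows that $t'{\restriction}\eta$ forces the following: if $f_\eta\in S$, then $C_\eta=\{n\mid f^n_\eta\in S\}\in U_\eta$. Indeed, membership in $B_\eta$ takes care of all $m$ beyond a fixed bound, and convergence to $f_\eta$ takes care of the rest.

Strengthen $p\wedge t'$ at each $\eta\in I\setminus\zeta$ by intersecting with $C_\eta$ whenever $C_\eta\in U_\eta$. By induction on $\xi\ge\zeta$, the resulting condition forces $f_\xi\in S$. Limit steps hold because membership in $S$ is preserved by pointwise limits. In particular, the condition forces $f\in S$. ∎

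## 7. Clocks and Stopping Rules

**Definition 7.1.** A closed window $(t,I)$ is *good* if the following holds for each even $\eta\in I$ whose block ordinal $\xi$ is nonzero. There is an increasing sequence of even $\eta_j\in I\cap\xi$, cofinal in $I\cap\xi$, such that $t$ forces $\{y_{\eta_j}\mid j<\omega\}\in\dot U_\eta$.

Fix a good window. Write $I$ as an increasing union of finite sets $F_n$. Let $\Sigma_n$ be the finite set of partial functions from $F_n$ to $\{0,\dots,n\}$.

The next lemma says that at a typical clock time $n$, the past is described by one of finitely many states. It is essential that the sets $\Sigma_n$ do not depend on the sequence $\langle b_n\rangle$.

**Lemma 7.2.** *Let $\eta\in I$ be even and let $b_n\in\mathbb A_\eta$. Suppose that for almost all $n$, we have $\mu_\sigma(b_n)=1$ for every $\sigma\in\Sigma_n$ with domain contained in $\eta$. Then $\|\{n\mid b_n\}\in\dot U_\eta\|=1$.*

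*Proof.* We use induction on $\eta$. Let $\xi$ be its block ordinal. It suffices to prove the conclusion below each assignment of values to the finite set $I\cap[\xi,\eta)$. Substituting such an assignment into $b_n$ preserves the hypothesis, by (2), because the assignment belongs to $\Sigma_n$ for almost all $n$. So we may assume that $b_n\in\mathbb A_\xi$. If $\xi=0$, then $b_n=1$ for almost all $n$, and we are done.

Otherwise, take $\langle\eta_j\rangle$ as in Definition 7.1, and put
$$e_j=\bigvee_n\big(\|y_{\eta_j}=n\|\wedge b_n\big).$$
Fix $j$. For almost all $n$, and all $\sigma\in\Sigma_n$ with domain contained in $\eta_j$, we have $\sigma\cup\{(\eta_j,n)\}\in\Sigma_n$. Hence by (2),
$$\mu_\sigma(e_j^{\eta_j,n})=\mu_{\sigma\cup\{(\eta_j,n)\}}(b_n)=1.$$
The induction hypothesis at $\eta_j$ and Lemma 5.2(b) give $E_{\eta_j}e_j=1$.

By Lemma 5.2(d), applied in $\mathbb P_\xi$, almost all $e_j$ are forced to hold. So $\{n\mid b_n\}$ almost contains $\{y_{\eta_j}\mid j<\omega\}$, which belongs to $U_\eta$. ∎

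For the rest of this section, let $\langle\eta_j\mid j<\omega\rangle$ be an increasing sequence of even elements of $I$ which is cofinal in $\delta$. Put $z=\langle y_{\eta_j}\mid j<\omega\rangle$. By Fact 3.2(b), $z(j)\ge j$ for almost all $j$.

**Lemma 7.3.** *For every local name $\dot X\subseteq\omega$, there is a Borel function $\varphi\colon\omega^\omega\to[\omega]^\omega$ such that $t$ forces that $\varphi(z)$ is almost contained in $\dot X$ or in its complement.*

*Proof.* A *process* is a sequence $\varepsilon=\langle\varepsilon_j\rangle$ with $\varepsilon_j\in\mathbb A_{\eta_j}$. A *rule* is a sequence $\rho=\langle\rho_j\rangle\in V$ of functions $\rho_j\colon\omega^\omega\to\omega\setminus(j+1)$ such that the truth of $\rho_j(u)=k$ depends only on $u{\restriction}k$. Define
$$\varepsilon_{\rho_j}=\bigvee_k\big(\|\rho_j(z)=k\|\wedge\varepsilon_k\big),\qquad K_\rho\varepsilon=\langle E_{\eta_j}\varepsilon_{\rho_j}\mid j<\omega\rangle.$$
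Rules are composed by $(\rho\rho')_j(u)=\rho'_{\rho_j(u)}(u)$. We will complete this operation to a compact semigroup and use an idempotent.

Let $J$ be the set of triples $(j,n,\sigma)$ with $\sigma\in\Sigma_n$ and $\operatorname{dom}\sigma\subseteq\eta_j$. Define $\Theta_\rho(\varepsilon)\in2^J$ by
$$\Theta_\rho(\varepsilon)(j,n,\sigma)=\mu_{\sigma\cup\{(\eta_j,n)\}}(\varepsilon_{\rho_j}).$$
Let $\Omega$ be the closure of the set of all $\Theta_\rho$ in the compact space of functions from processes to $2^J$.

*Step 1: If $\Theta_\rho(\varepsilon)=\Theta_{\rho'}(\varepsilon)$, then $K_\rho\varepsilon=K_{\rho'}\varepsilon$.* Fix $j$. By (2), Lemma 7.2 applies at $\eta_j$ to
$$b_n=\big((\varepsilon_{\rho_j})^{\eta_j,n}\leftrightarrow(\varepsilon_{\rho'_j})^{\eta_j,n}\big).$$
Now use Lemma 5.2(b).

*Step 2: For $\vartheta\in\Omega$ and a finite set $\mathcal E$ of processes, some $\Theta_\rho$ agrees with $\vartheta$ on $\mathcal E$.* For fixed $j$ and $n$, only finitely many triples $(j,n,\sigma)$ exist. So some rule $\rho^{j,n}$ gives the required values at all of them, for all $\varepsilon\in\mathcal E$. Put $\rho_j(u)=\rho_j^{j,u(j)}(u)$. This defines a rule. It agrees with $\rho^{j,n}_j$ when $z(j)=n$, which is all that $\mu_{\sigma\cup\{(\eta_j,n)\}}$ sees.

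By these two steps, we can define $K_\vartheta\varepsilon=K_\rho\varepsilon$ for any $\rho$ with $\Theta_\rho(\varepsilon)=\vartheta(\varepsilon)$.

*Step 3: $\Theta_{\rho\rho'}(\varepsilon)=\Theta_\rho(K_{\rho'}\varepsilon)$ and $K_{\rho\rho'}=K_\rho K_{\rho'}$.* Apply Lemma 5.2(d) to $e_k=\varepsilon_{\rho'_k}$. For each $j$, this gives a tail $A$ from $\eta_{j+1}$ with
$$[A]\le\big(\varepsilon_{(\rho\rho')_j}\leftrightarrow(K_{\rho'}\varepsilon)_{\rho_j}\big).$$
The two identities follow from (3) and from the uniqueness in Lemma 5.1, respectively.

*Step 4: The semigroup.* For $\vartheta,\vartheta'\in\Omega$, define $(\vartheta\vartheta')(\varepsilon)=\vartheta(K_{\vartheta'}\varepsilon)$. Given a finite $\mathcal E$, choose $\rho'$ matching $\vartheta'$ on $\mathcal E$, and $\rho$ matching $\vartheta$ on $K_{\vartheta'}[\mathcal E]$. By Step 3, $\rho\rho'$ matches $\vartheta\vartheta'$ on $\mathcal E$. Hence $\vartheta\vartheta'\in\Omega$ and $K_{\vartheta\vartheta'}=K_\vartheta K_{\vartheta'}$.

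The last identity makes the product associative, and $\vartheta\mapsto\vartheta\vartheta'$ is continuous for each $\vartheta'$. The Ellis–Numakura lemma says that every nonempty compact Hausdorff semigroup with this continuity property has an idempotent [HS98, Theorem 2.5]. Fix an idempotent $\vartheta\in\Omega$.

*Step 5: The unsplit set.* Let $\varepsilon_j=E_{\eta_j}\|z(j)\in\dot X\|$ and $\nu=K_\vartheta\varepsilon$, so that $K_\vartheta\nu=\nu$. Choose $\rho$ matching $\vartheta$ on $\{\varepsilon,\nu\}$. Then $K_\rho\varepsilon=K_\rho\nu=\nu$. By Lemma 5.2(d), it is forced that for almost all $j$,
$$z(j)\in X\leftrightarrow\varepsilon_j,\qquad\varepsilon_{\rho_j}\leftrightarrow\nu_j,\qquad\nu_{\rho_j}\leftrightarrow\nu_j.$$
Let $\tau_0=0$ and $\tau_{k+1}=\rho_{\tau_k}(z)$. The truth value of $\nu_{\tau_k}$ is eventually constant. Hence so are those of $\varepsilon_{\tau_k}$ and of $z(\tau_k)\in X$. The infinite set $\{z(\tau_k)\mid k<\omega\}$ is a Borel function of $z$, as required. ∎

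**Lemma 7.4.** *For every local name $\dot F\in\omega^\omega$, there is a Borel function $\Phi$ such that $t$ forces $\dot F\le^*\Phi(z)$.*

*Proof.* First let $\dot m$ be a local name for a natural number. Put
$$e_j=\bigvee_\psi E_{\eta_j}\|\dot m\le\psi(z)\|,$$
where $\psi$ ranges over the Borel functions $\omega^\omega\to\omega$. By the ccc, countably many functions $\psi_l$ suffice. Since $E_{\eta_j}\|z(j)\ge l\|=1$ for each $l$, the single function $u\mapsto\max_{l\le u(j)}\psi_l(u)$ attains the join. As this holds for every $j$, Lemma 5.2(a) gives $E_{\eta_j}e_{j+1}\le e_j$.

We claim that $e_j=1$. Otherwise, Lemma 5.2(d) and (T1) give $q\in Q$ which lies below $\neg e_k$ for all $k\ge j$. We may assume that $q$ decides $\dot m$. By (T2), a constant function $\psi$ then witnesses $q\le e_k$ for large $k$, a contradiction.

Applying this to $\dot m=\dot F(j)$, we get Borel functions $\psi^j$ with $E_{\eta_j}\|\dot F(j)\le\psi^j(z)\|=1$. By Lemma 5.2(d), $\Phi(u)=\langle\psi^j(u)\mid j<\omega\rangle$ works. ∎

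## 8. Choosing the Ultrafilters

We now work under the hypotheses of Theorem 1.1. Global square, which Jensen proved in $L$ (see [Dev84]), provides clubs $K_\beta\subseteq\beta$ for the singular limit ordinals $\beta$. They satisfy $\operatorname{otp}K_\beta<\beta$, and $K_\alpha=K_\beta\cap\alpha$ for every limit point $\alpha<\beta$ of $K_\beta$.

For limit $\beta\le\omega_1$, put $D_\beta=\beta$. For limit $\beta>\omega_1$ of cofinality at most $\omega_1$, recursively let $D_\beta$ be the image of $D_{\operatorname{otp}K_\beta}$ under the increasing enumeration of $K_\beta$. If $\operatorname{cf}\beta=\omega$, then $D_\beta$ is countable and cofinal in $\beta$. Induction on $\gamma$ and the coherence of the $K_\beta$ give:
$$\text{if }\operatorname{cf}\gamma=\omega_1,\text{ then }D_\beta=D_\gamma\cap\beta\text{ for club many }\beta<\gamma.\tag{4}$$
This persists to cofinality preserving extensions.

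Add $\lambda$ Cohen subsets of $\omega_1$ with countable conditions, and call the resulting model $V$. It has the same reals and cofinalities as the original model. It satisfies CH, $\lambda^{<\lambda}=\lambda$, and $\mu^{\aleph_0}<\lambda$ for all $\mu<\lambda$. Moreover:
$$\text{any fewer than }\lambda\text{ dense subsets of the tree }\omega_1^{<\omega_1}\text{ are met by one branch.}\tag{5}$$
Indeed, by the $\aleph_2$-cc, the dense sets appear in an intermediate extension by fewer than $\lambda$ of the Cohen subsets.

Call a model $M$ *suitable* if it contains $\langle D_\beta\mid\beta<\lambda\rangle$ and if $D_{\sup(M\cap\alpha)}\subseteq M$ for every $\alpha\in M\cap\lambda$ of uncountable cofinality.

**Lemma 8.1.** *Every parameter belongs to a suitable model.*

*Proof.* Take a continuous $\in$-chain $\langle M_i\mid i<\omega_1\rangle$ of models containing the parameter and the sequence of the $D_\beta$. Let $\alpha<\lambda$ have uncountable cofinality and lie in the union of the chain.

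From some point on, the ordinals $\beta_i=\sup(M_i\cap\alpha)\in M_{i+1}$ increase strictly and continuously. Their supremum $\gamma$ has cofinality $\omega_1$. By (4), $D_{\beta_i}=D_\gamma\cap\beta_i$ for a club of $i$. At a limit point $i$ of this club, $D_{\beta_i}$ is a union of countable sets $D_{\beta_j}\in M_i$, and so $D_{\beta_i}\subseteq M_i$. A diagonal intersection over all $\alpha$ gives a suitable $M_i$. ∎

For $\xi$ of cofinality $\omega$, let $d_\xi$ be the union of the blocks which meet $D_\xi$. Call two stems on $d_\xi$ equivalent if they differ at finitely many points. For each class, fix a stem in it and an increasing sequence $\langle\eta_j\rangle$ of its even open coordinates, cofinal in $\xi$.

The generic filter determines one class. Let $z_\xi=\langle y_{\eta_j}\mid j<\omega\rangle$ for the corresponding sequence. Any stem whose domain contains $d_\xi$ determines this sequence and leaves almost all of its terms open.

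From now on, iterations have block ordinal length. They use $\mathbb P_\xi$-names $\mathcal C_\xi$ and $\mathcal W_\xi$, with
$$U_{\xi+2k}=\mathcal C_\xi,\qquad U_{\xi+2k+1}=\mathcal W_\xi$$
for each block ordinal $\xi$. Put $c_\xi=\{y_{\xi+2k}\mid k<\omega\}$ and $x_\xi=\{y_{\xi+2k+1}\mid k<\omega\}$. By Fact 3.2(b), these sets are infinite, and they are almost contained in every member of $\mathcal C_\xi$ and of $\mathcal W_\xi$, respectively.

**Definition 8.2.** An iteration of length $\delta\le\lambda$ is *admissible* if the following holds for each block ordinal $\xi<\delta$. The ultrafilters $\mathcal C_\xi$ and $\mathcal W_\xi$ are forced to be selective, $c_\beta\in\mathcal C_\xi$ is forced for all block ordinals $\beta<\xi$, and:

- (A1) If $\xi=0$, then $\mathcal W_0=\mathcal C_0$.
- (A2) If $\operatorname{cf}\xi=\omega$, then $\mathcal C_\xi$ contains $\operatorname{ran}z_\xi$ and is generated, modulo finite sets, by sets $\Psi_i(z_\xi)$ for $i<\omega_1$, with each $\Psi_i$ Borel. Moreover, $\mathcal W_\xi=g_\xi(\mathcal C_\xi)$, where $\dot g_\xi$ is a nice $\mathbb P_\xi$-name for a strictly increasing function.
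- (A3) If $\operatorname{cf}\xi>\omega$, then either $\mathcal W_\xi=\mathcal C_\xi$, or $\xi$ carries a *tower*. A tower is a club $C_\xi\subseteq\xi$ of block ordinals, of order type less than $\kappa$, such that:
  - $x_\beta\in\mathcal W_\gamma$ for all $\beta<\gamma$ in $C_\xi\cup\{\xi\}$;
  - at each limit point $\beta$ of $C_\xi$ of countable cofinality, $g_\beta$ is forced to equal a fixed Borel function of $\langle x_{\min(C_\xi\setminus\gamma)}\mid\gamma\in D_\beta\rangle$.

We regard the witnesses as part of the iteration.

Note that $\mathcal C_\beta\subseteq\mathcal C_\xi$ for $\beta<\xi$, and $\mathcal W_\beta\subseteq\mathcal W_\xi$ for $\beta\in C_\xi$.

We assign a *level* to each coordinate. Even coordinates have level $0$. The odd coordinates in the block of $\xi$ have level $\ell_\xi$, defined recursively as the least ordinal which is at least:

- $i+1$, if $\xi=\omega\cdot i$ with $i<\kappa$;
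- the level of each element of $\operatorname{supp}(\dot g_\xi)$, if $\operatorname{cf}\xi=\omega$;
- each $\ell_\beta$ with $\beta\in C_\xi$, if $\xi$ carries a tower.

Since $\kappa\ge\aleph_2$ is regular, all levels are below $\kappa$.

**Lemma 8.3.** *Consider an admissible iteration, a suitable model $M$ and an $M$-generic stem $t$. For $i\le\kappa$, let $I_i$ be the set of open coordinates of $t$ of level at most $i$. Then $(t,I_i)$ is good. In particular, admissible iterations are tame.*

*Proof.* Let $\eta\in I_i$ have block ordinal $\xi$, and let $\dot X$ be local below $\eta$. Splitting into cases according to the values on $I_i\cap[\xi,\eta)$, we may assume that $\dot X$ is local below $\xi$. If $\xi=0$, then $\|\dot X\in\dot U_\eta\|$ is $0$ or $1$.

Otherwise, put $\beta=\xi$ if $\operatorname{cf}\xi=\omega$, and $\beta=\sup(M\cap\xi)$ if $\operatorname{cf}\xi>\omega$. In both cases $\operatorname{cf}\beta=\omega$, $d_\beta\subseteq M$ and $I_i\cap\xi=I_i\cap\beta$. Thus $z_\beta$ and $\dot X$ are local below $\beta$, and
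$$\|\dot X\in\mathcal C_\xi\|=\|\dot X\in\mathcal C_\beta\|=\bigvee_{j<\omega_1}\|\Psi_j(z_\beta)\subseteq^*\dot X\|\in\mathbb A_\beta,$$
where the $\Psi_j$ are the witnesses at $\beta$. This proves closedness at $\eta$ whenever $U_\eta=\mathcal C_\xi$. The sequence defining $z_\beta$, with finitely many terms removed, witnesses Definition 7.1.

In the remaining cases, $\eta$ is odd and $\ell_\xi\le i$. We claim that $g_\beta$ is local below $\beta$. If $\beta=\xi$, this follows from Lemma 4.2. If $\xi$ carries a tower, then $C_\xi\in M$, so $\beta$ is a limit point of $C_\xi$. For $\gamma\in D_\beta$, the block of $\min(C_\xi\setminus\gamma)$ lies in $M\cap\beta$, and its coordinates have level at most $i$. So the claim follows from (A3).

Finally, $X\in\mathcal W_\xi$ iff $X\in\mathcal W_\beta$, iff $g_\beta^{-1}[X]\in\mathcal C_\beta$. The Boolean value of the last statement lies in $\mathbb A_\beta$, by the computation above. ∎

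**Lemma 8.4.** *Every admissible iteration of length $\delta<\lambda$ can be extended by one block. If $\operatorname{cf}\delta=\omega$, we can prescribe $\dot g_\delta$. If $\operatorname{cf}\delta>\omega$, we can prescribe any club $C_\delta$ which meets the requirements of (A3) below $\delta$.*

*Proof.* For $\delta=0$, use CH.

Suppose $\operatorname{cf}\delta>\omega$. The sets $c_\beta$ form a $\subseteq^*$-decreasing sequence. Every colouring of pairs in $V[G_\delta]$ belongs to some $V[G_\beta]$ with $\beta<\delta$, and then $c_\beta$ is homogeneous for it after removing a finite set. So the $c_\beta$ generate a selective ultrafilter $\mathcal C_\delta$. The same argument applies to $\langle x_\beta\mid\beta\in C_\delta\rangle$.

Suppose $\operatorname{cf}\delta=\omega$. Let $\mathcal F$ be the set of Borel functions $\omega^\omega\to[\omega]^\omega$, which has size $\aleph_1$. Given $H\colon\omega_1\to\mathcal F$, define Borel functions $\Psi_i$ as follows.

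- $\Psi_0(u)=\operatorname{ran}u$ if this set is infinite, and $\Psi_0(u)=\omega$ otherwise.
- $\Psi_{i+1}(u)$ is the image of $H(i)(u)$ under the increasing enumeration of $\Psi_i(u)$.
- At a limit $i$, $\Psi_i(u)$ is the diagonal pseudo-intersection of the earlier sets along a fixed cofinal $\omega$-sequence in $i$.

The function $\Psi_i$ depends only on $H{\restriction}i$. Write $Y_i=\Psi_i(z_\delta)$.

Consider a good full window $(t,I)$ of $\mathbb P_\delta$ with $d_\delta\subseteq\operatorname{dom}t$, and local names $\dot X\subseteq\omega$ and $\dot F\in\omega^\omega$. We impose two requirements on $H$:

1. for some $i$, $t$ forces that $Y_i$ is almost contained in $\dot X$ or in its complement;
2. for some $i$, $t$ forces that $\dot F(n)<n'$ for almost all pairs $n<n'$ of consecutive elements of $Y_i$.

Each requirement is met on a dense subset of $\mathcal F^{<\omega_1}$. To see this, let $H{\restriction}i$ be given, and let $e$ be the increasing enumeration of $Y_i$, which is local. We use Section 7 with a final segment of $z_\delta$ whose coordinates are open in $t$.

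For the first requirement, apply Lemma 7.3 to $e^{-1}[\dot X]$ to obtain $H(i)$. For the second, apply Lemma 7.4 to obtain a Borel $\Phi$ with $\dot F\circ e\le^*\Phi(z_\delta)$. Let $H(i)(u)=\{k_0<k_1<\dots\}$ with $k_{l+1}>\Phi(u)(k_l)$. Then $e(k_{l+1})\ge k_{l+1}>F(e(k_l))$ for almost all $l$.

There are at most $|\delta|^{\aleph_0}<\lambda$ windows. Each has at most $\aleph_1$ local names, up to equality of Boolean values. By (5), one $H$ meets all the requirements.

By Lemmas 4.2, 8.1 and 8.3, any condition is compatible with a stem $t$ as above for which given names are local. So the tower $\langle Y_i\mid i<\omega_1\rangle$ generates an ultrafilter $\mathcal C_\delta$ in $V[G_\delta]$. It is a P-point because $\omega_1$ is preserved, and a Q-point by the second requirement.

For $\beta<\delta$, we have $\operatorname{ran}z_\delta\subseteq^*c_\beta$. Indeed, the terms coming from the block of $\beta$ lie in $c_\beta$, and Fact 3.2(b) handles the terms from later blocks. Hence $c_\beta\in\mathcal C_\delta$. Finally, the image of $\mathcal C_\delta$ under any strictly increasing function is selective. ∎

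## 9. $\mathfrak b=\mathfrak s=2^{\aleph_0}=\lambda$ and $\mathfrak h\ge\kappa$

Let $\mathbb R$ be the poset of admissible iterations of length less than $\lambda$, ordered by end-extension. It is ${<}\lambda$-closed, since unions of admissible iterations are admissible. We identify an iteration with its sequence of witnesses, including $\mathcal C_0$. Since $\lambda^{<\lambda}=\lambda$, induction shows that each $\mathbb P_\delta$ has at most $\lambda$ conditions and nice names. So $|\mathbb R|=\lambda$, and $\mathbb R$ preserves cofinalities.

Let $K$ be $\mathbb R$-generic. By Lemma 8.4, its union is an iteration of length $\lambda$. Nice names have size at most $\aleph_1<\lambda$. So the posets $\mathbb P_\delta$ for $\delta<\lambda$, and their nice names, are the same in $V$ and $V[K]$. In particular, the union is admissible in $V[K]$.

Let $G$ be $\mathbb P_\lambda$-generic over $V[K]$. Our final model is $V[K][G]$, and from now on $V[G_\xi]$ abbreviates $V[K][G_\xi]$.

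By Lemma 3.3, all cofinalities are preserved. By Lemma 8.3 and Theorem 6.1 with $\zeta=0$, the final model has the Laver property over $V[K]$, which has the same reals as the original ground model. Hence no real is Cohen or random over that model of CH [BJ95, §7.2]. This proves (M1).

Counting nice names gives $2^{\aleph_0}\le\lambda$. By the $\aleph_2$-cc, any fewer than $\lambda$ reals lie in some $V[G_\xi]$, with $\xi<\lambda$ a block ordinal. The set $c_\xi$ diagonalises a selective ultrafilter of that model. So none of these reals splits $c_\xi$, and the increasing enumeration of $c_\xi$ dominates them. This proves (M2).

**Lemma 9.1.** *In $V[K][G]$, $\mathfrak h\ge\kappa$.*

*Proof.* Let $\theta<\kappa$ be an infinite cardinal. Suppose $r\in\mathbb R$ forces that $\dot{\mathcal D}_i$, for $i<\theta$, are $\mathbb P_\lambda$-names for dense open sets.

We build a descending sequence $\langle r_i\mid i\le\theta\rangle$ below $r$. The iteration $r_i$ will have a last block ordinal $\xi_i$. The $\xi_i$ will increase continuously, and $x_{\xi_j}\in\mathcal W_{\xi_i}$ will be forced for $j<i$. Start with any $r_0\le r$ which has a last block.

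Suppose $r_i$ is given. It forces that there is a nice $\mathbb P_\lambda$-name $\dot B$ for a subset of $x_{\xi_i}$ belonging to $\dot{\mathcal D}_i$. Such a name lies in $V$ and has bounded support. Extend $r_i$ to an iteration which decides $\dot B$, whose length $\xi_{i+1}$ has cofinality $\omega$, and such that $\dot B$ is a $\mathbb P_{\xi_{i+1}}$-name.

Obtain $r_{i+1}$ from Lemma 8.4, with $g_{\xi_{i+1}}$ the increasing enumeration of $B$. Then $B\in\mathcal W_{\xi_{i+1}}$. So the induction hypothesis is maintained, and $x_{\xi_{i+1}}\subseteq^*B$ is forced to belong to $\mathcal D_i$.

At a limit $k\le\theta$, take the union of the earlier iterations. Its length is $\xi_k=\sup_{i<k}\xi_i$, and $C=\{\xi_i\mid i<k\}$ is club in $\xi_k$.

- If $\operatorname{cf}k=\omega$, add a block in which $g_{\xi_k}$ enumerates a pseudo-intersection of $\langle x_{\min(C\setminus\gamma)}\mid\gamma\in D_{\xi_k}\rangle$, computed from this sequence by a Borel function.
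- If $\operatorname{cf}k>\omega$, then $C$ has order type less than $\kappa$ and meets the requirements of (A3), by our choices at earlier limits. Add a block carrying this tower.

The last condition $r_\theta$ forces that $x_{\xi_\theta}\in\bigcap_{i<\theta}\mathcal D_i$. By density in $\mathbb R$, the lemma follows. ∎

## 10. $\mathfrak g\le\kappa$

For $i<\kappa$, let $W_i$ be the set of all $\dot X[G]\subseteq\omega$, where $\dot X$ is a nice name whose support contains only coordinates of level at most $i$. The sets $W_i$ increase and are closed under finite changes. Their union is $\mathcal P(\omega)$, since supports have size at most $\aleph_1<\kappa$.

Put $a_i=\langle y_{\omega\cdot i+2k+1}\mid k<\omega\rangle$. The coordinates occurring here have level greater than $i$.

**Lemma 10.1.** *If $X_0,X_1\in W_i$ and $\Phi$ is a ground model Borel function, then $\Phi(X_0,X_1)\ne a_i$.*

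*Proof.* Suppose $p$ forces equality. Take a suitable $M$ containing $p$, $i$ and the two names, and an $M$-generic $t\supseteq\operatorname{st}(p)$. Put $r=p\wedge t$. The window $(t,I_i)$ is closed by Lemma 8.3, and $\dot X_0$ and $\dot X_1$ are local for it by Lemma 4.2.

Choose $k$ such that $\eta=\omega\cdot i+2k+1$ is open in $r$. Note that $\eta\notin I_i$. Extend $r{\restriction}\eta$ to some $r'$ which forces two distinct numbers $n_0,n_1$ into $r(\eta)$. For $l<2$, let $r_l$ consist of $r'$ below $\eta$, the value $n_l$ at $\eta$, and $r$ above $\eta$.

Then $r_l$ lies below $\|\Phi(\dot X_0,\dot X_1)(k)=n_l\|$, which belongs to the algebra of the window. By Lemma 4.3, $r_l^\flat$ also lies below this value. But $r_0^\flat$ and $r_1^\flat$ have the same stem, so they are compatible. This is a contradiction. ∎

**Corollary 10.2.** *In $V[K][G]$, $\mathfrak g\le\kappa$.*

*Proof.* Let $\mathcal G_i$ be the family of infinite sets which have no infinite subset in $W_i$. These families are open, and their intersection is empty.

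Let $\langle J_n\mid n<\omega\rangle$ be an interval partition. Its set of endpoints lies in $W_j$ for some $j\ge i$. Let $A$ be the union of those $J_n$ for which $n$ codes an initial segment of $a_j$. Any infinite subset of $A$, together with the partition, computes $a_j$. By Lemma 10.1, no such subset lies in $W_j\supseteq W_i$. Thus $A\in\mathcal G_i$, and $\mathcal G_i$ is groupwise dense. ∎

Together with Lemma 9.1 and $\mathfrak h\le\mathfrak g$, this proves (M3).

## 11. The Borel Conjecture

**Lemma 11.1.** *In $V[K][G]$, no $X\subseteq2^\omega$ of size $\aleph_1$ has strong measure zero.*

*Proof.* By the $\aleph_2$-cc, $X\in V[G_\xi]$ for some block ordinal $\xi<\lambda$. Put $n_k=y_{\xi+k}$. Suppose $X$ has strong measure zero. Then there are $s_k\in2^{n_k}$ such that each element of $X$ extends infinitely many $s_k$. Theorem 6.1 with $\zeta=\xi+\omega$ gives a sequence $\langle S_k\rangle\in V[G_{\xi+\omega}]$ with $s_k\in S_k\subseteq2^{n_k}$ and $|S_k|\le k+1$.

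Choose a name for this sequence which is forced to satisfy the last two properties. By Lemmas 4.2, 8.1 and 8.3, there is a closed full window $(t,I)$ of $\mathbb P_{\xi+\omega}$ for which this name is local, with $t\in G$ and with the block of $\xi$ contained in $\operatorname{dom}t$.

Once $n_k$ is known, $S_k$ has finitely many possible values. Applying $E_{\xi+k+1}$ to their Boolean values therefore defines a $\mathbb P_{\xi+k+1}$-name for a set $S'_k\subseteq2^{n_k}$ of size at most $k+1$. By Lemma 5.2(d), $S_k=S'_k$ for almost all $k$.

Hence $V[G_\xi]$ contains a function $S$ on nonempty finite sequences with the following properties. For $\tau\in\omega^k$, the set $S(\tau^\frown n)\subseteq2^n$ has size at most $k+1$, and $S_k=S(n_0,\dots,n_k)$ for almost all $k$.

Work in $V[G_\xi]$. List the members of $S(\tau^\frown n)$, padded with zeros, among reals $u_{\tau,n,l}$ for $l\le k$. Let $u_{\tau,l}$ be the $U_{\xi+k}$-limit of $u_{\tau,n,l}$ as $n$ varies. There are only countably many such limits, so some $x\in X$ differs from all of them. For each $\tau\in\omega^k$, we then have
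$$\{n\mid x{\restriction}n\notin S(\tau^\frown n)\}\in U_{\xi+k}.$$
By Fact 3.2(b), $x{\restriction}n_k\notin S_k$ for almost all $k$. This contradicts the choice of the $s_k$. ∎

This proves (M4), and the proof of Theorem 1.1 is complete.

## 12. Limitations and Open Questions

The arithmetic restriction on $\lambda$ was used only to count the requirements in Lemma 8.4. Global square was used only to find suitable models. We do not know whether the construction can do without some such coherence principle.

We also tried to raise $\operatorname{cov}(\mathcal M)$ by inserting reals which are Cohen over small submodels. This destroys the Laver property, and we found no substitute for it under which the ultrafilters of Section 8 could still be constructed.

**Question A.** *Is $\aleph_1<\operatorname{cov}(\mathcal M)<\mathfrak h$ consistent?*

Our poset removes the restriction $\mathfrak d=\aleph_1$ of [GK18], but it is not a lim sup creature forcing. It therefore does not literally answer Question B of that paper. It also forces $\mathfrak b=2^{\aleph_0}$, so the right side of Cichoń's diagram is not separated above $\mathfrak d$. It would be interesting to combine the two constructions.

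**Question B.** *Is there a model with the Laver property over $L$ in which*
$$\aleph_1<\mathfrak h=\mathfrak d<\operatorname{non}(\mathcal M)<\operatorname{non}(\mathcal N)<\operatorname{cof}(\mathcal N)<2^{\aleph_0}\,?$$
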